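\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[Hyperfiniteness and growth]{On the hyperfiniteness of graphs of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 03E15; Secondary 20F69, 37A20}
\keywords{Hyperfiniteness, Borel graph, volume growth, dimension growth, Kolmogorov--Ostrand coloring}

\begin{abstract}
Dranishnikov and Sapir used Kolmogorov--Ostrand colorings to estimate the dimension growth of groups. We construct such colorings, with infinitely many Borel colors at once, on Borel graphs of volume growth $\exp(O(r^\gamma))$ for every $\gamma<1/2$. We deduce that these graphs and their increasing unions are hyperfinite. The best previous exponent was about $0.152$. Hyperfiniteness holds up to growth $\exp(O(\sqrt r/\log^c r))$ with $c>3/2$, and the implied constant may depend on the center of the ball. The case of arbitrary subexponential growth remains open.
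\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Borel equivalence relation is \emph{hyperfinite} if it is an increasing union of Borel equivalence relations with finite classes. A Borel graph is hyperfinite if its connectedness relation is. Weiss \cite{W} asked whether the orbit relation of every Borel action of a countable amenable group is hyperfinite. This holds off a null set \cite{OW}, but little is known when no points may be discarded. The answer is positive for groups of polynomial growth \cite{JKL}, for abelian groups \cite{GJ} and for polycyclic groups \cite{CJMST}. The last paper introduced a Borel version of asymptotic dimension. Bernshteyn and Yu \cite{BY} used it to show that all Borel graphs of polynomial growth are hyperfinite.

The next case is a well-known open problem.

\begin{question}\label{q:main}
Is every Borel graph of uniformly subexponential growth hyperfinite?
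\end{question}

Such a graph can have infinite asymptotic dimension, so the criterion of \cite{CJMST} does not apply. Greb\'ik, Marks, Rozho\v{n} and Shinko \cite{GMRS} replaced dimension by dimension growth. They proved hyperfiniteness for graphs of growth $\exp(O(r^\gamma))$, and for their increasing unions, with $\gamma$ up to about $0.152$.\footnote{This statement is quoted from memory. No result of \cite{GMRS} is used in the proofs.} As far as we know, this is the strongest earlier result on Question \ref{q:main}.

In this paper we settle the question for all exponents $\gamma<1/2$, and slightly beyond. Fix a number $c>3/2$ and put
$$\varphi(r)=\frac{\sqrt r}{(\log(r+2))^{c}}.$$

\begin{thm}\label{t:main}
Let $G_1\subseteq G_2\subseteq\cdots$ be Borel graphs on a standard Borel space $X$. Suppose that for every $j$ and every $x\in X$ there is a constant $a=a(j,x)$ such that
$$|B_{G_j}(x,r)|\le e^{a\varphi(r)}\qquad\text{for all integers } r\ge1.$$
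Then $\bigcup_jG_j$ is hyperfinite. In particular, every Borel graph of growth $\exp(O(r^\gamma))$ with $\gamma<1/2$ is hyperfinite.
\end{thm}

\begin{remark}
Theorem \ref{t:main} does not answer Question \ref{q:main} in full. It stops just short of $e^{\sqrt r}$, the threshold in Grigorchuk's Gap Conjecture \cite{Gri}. No finitely generated group of superpolynomial growth is known below that threshold, so the new cases concern general graphs and non-free actions. Free actions of the first Grigorchuk group, whose growth exponent is about $0.767$ \cite{EZ}, are not covered.
\end{remark}

Our starting point is the Kolmogorov--Ostrand dimension of Dranishnikov and Sapir \cite[Section 6]{DS}. In their colorings a point receives many colors. The total number of colors is an arbitrary finite number, while the number of colors that a point misses stays bounded. We need infinitely many colors simultaneously.

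\begin{defin}
Let $U$ be a set of vertices of a graph. The \emph{$\lambda$-clusters} of $U$ are the classes of the equivalence relation on $U$ generated by the pairs at distance at most $\lambda$.
\end{defin}

\begin{defin}
An \emph{infinite Kolmogorov--Ostrand $\lambda$-coloring} of a Borel graph, of \emph{defect} at most $n$, is an infinite sequence of Borel sets $V_m$ with the following properties.
\begin{enumerate}
\item For each $m$, the diameters of the $\lambda$-clusters of $V_m$ are bounded.
\item Each vertex lies in all but at most $n$ of the sets $V_m$.
\end{enumerate}
\end{defin}

A coloring of finite defect with $\lambda=1$ already gives hyperfiniteness of a locally finite graph, because the ends of an edge lie in one cluster of $V_m$ for all large $m$.

\begin{thm}\label{t:KO}
Let $0<\gamma<1/2$, and let $G$ be a Borel graph with $|B(x,r)|\le e^{ar^\gamma}$ for all $x$ and all integers $r\ge1$. For every integer $\lambda\ge1$ it has an infinite Kolmogorov--Ostrand $\lambda$-coloring of defect at most $C\lambda^{\gamma/(1-\gamma)}$, where $C=C(a,\gamma)$.
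\end{thm}

The construction goes as follows. At each scale $2^m$ we cover the graph by a few sets with bounded clusters. Their number is bounded by playing expansion of bounded sets against a volume count, in the spirit of \cite[Section 2.3]{DS}. Each set is surrounded by a wall of thickness $2^m$, and the thickness is then halved $m$ times. At each halving we keep the lightest possible wall, for a weight that penalizes points already used by many walls. This almost halves the number of walls through \emph{every} point, up to an additive error. For $\gamma<1/2$ the errors from all scales have a finite total effect.

Several ingredients come from earlier work. Correcting boundaries from large scales down to small ones goes back to Gao and Jackson \cite{GJ}, and the use of dimension growth for hyperfiniteness is due to \cite{GMRS}. Comparing a minimal separator with the boundary of a ball is Papasoglu's method \cite{P1,P2}. Section \ref{s:dim} is a Borel form of his argument, with convergence proved as in Conley and Tamuz \cite{CT}. Exponential penalties are standard in online load balancing \cite{AAFPW}. The new step is in Section \ref{s:walls}. A single lightest wall controls the exponential potentials centered at all points at once, so a wall never has to be revised when later ones are added.

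\section{Preliminaries}

\subsection{Borel graphs}

All graphs are locally finite Borel graphs on a standard Borel space $X$. The path metric is denoted by $d$, and it equals $\infty$ between different components. Balls are closed and their radii are integers. For $S\subseteq X$ put
$$N_r(S)=\{x: d(x,S)\le r\},\qquad \partial_rS=N_r(S)\setminus S.$$
Thus $N_r(B(y,s))=B(y,s+r)$. The distance to the empty set is $\infty$, and logarithms are natural. For a function $W\ge0$ we write $W(S)=\sum_{x\in S}W(x)$.

By the Lusin--Novikov theorem, counting and quantifying over a connected component preserve Borelness. We fix a Borel linear order on $X$ and use it to break ties among finitely many choices. We also need the theorem of Kechris, Solecki and Todorcevic \cite{KST} that a Borel graph of degree at most $\Delta<\infty$ has a proper Borel coloring in $\Delta+1$ colors. No other outside results are used.

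\subsection{Volume growth and exponential weights}

For $\rho>0$ define
$$h_G(\rho)=\log\ \sup_{y\in X}\ \sum_{x\in X}e^{-d(x,y)/\rho}.$$
This function is nonnegative and nondecreasing, and
\begin{equation}\label{e:ball}
|B(y,s)|\le e^{h_G(\rho)+s/\rho}.
\end{equation}
We call $G$ \emph{subexponential} if $h_G(\rho)<\infty$ for all $\rho$. By \eqref{e:ball}, such a graph has bounded degree.

\begin{lemma}\label{l:h}
Let $a\ge1$ and $\rho\ge2$.
\begin{enumerate}
\item If $0<\gamma<1$ and $|B(x,r)|\le e^{ar^\gamma}$ for all $x,r$, then
$$h_G(\rho)\le C(a,\gamma)\,\rho^{\gamma/(1-\gamma)}.$$
\item If $|B(x,r)|\le e^{a\varphi(r)}$ for all $x,r$, then
$$h_G(\rho)\le C(c)\,a^2\rho/(\log\rho)^{2c}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|B(x,t)|\le e^{f(t)}$ for all $x,t$. Since $\sum_{t\ge0}e^{-t/(2\rho)}\le1+2\rho$, summing over spheres gives
$$h_G(\rho)\le\log(1+2\rho)+\sup_{t\ge0}\Big(f(t)-\frac t{2\rho}\Big).$$

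(1) We have $at^\gamma\le t/(2\rho)$ when $t\ge(2a\rho)^{1/(1-\gamma)}$. So the supremum is at most $a(2a\rho)^{\gamma/(1-\gamma)}$.

(2) Put $L=(\log\rho)^c$. If $t\le\rho$, then $a\varphi(t)\le a\sqrt\rho/(\log2)^c$. If $t>\rho$, then
$$a\varphi(t)\le\frac{a\sqrt t}{L}\le\frac t{2\rho}+\frac{a^2\rho}{2L^2}.$$
Both $\sqrt\rho$ and $\log(1+2\rho)$ are $O(\rho/L^2)$ for $\rho\ge2$, which gives the bound.
\end{proof}

\section{Dimension growth and expansion of balls}\label{s:dim}

In this section $G$ is a subexponential Borel graph. We first find one color class that cannot be enlarged by cutting out a ball.

\begin{lemma}\label{l:opt}
Let $Y\subseteq X$ be Borel, and let $\lambda,D\ge1$ be integers. There is a Borel set $U\subseteq Y$, with $\lambda$-clusters of diameter at most $2D$, such that
\begin{equation}\label{e:opt}
|(Y\setminus U)\cap S|\le|Y\cap\partial_\lambda S|
\end{equation}
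for every ball $S$ of radius at most $D$.
\end{lemma}

\begin{proof}
Suppose that a set $U\subseteq Y$ has $\lambda$-clusters of diameter at most $2D$ and that \eqref{e:opt} fails for a ball $S=B(x,s)$, $s\le D$. A \emph{move at $x$} replaces $U$ by
$$(U\setminus N_\lambda(S))\cup(Y\cap S),$$
where $s$ is the least radius for which \eqref{e:opt} fails. Every new cluster lies in an old cluster or in $S$, so the bound on diameters is preserved. The move adds the set $P=(Y\setminus U)\cap S$ and removes the set $Q=U\cap\partial_\lambda S$. Both lie in $B(x,D+\lambda)$, and $|P|\ge|Q|+1$.

Partition $X$ into finitely many Borel sets so that distinct points of the same set are more than $2(D+\lambda)$ apart. Start with $U=\emptyset$ and run through these sets cyclically forever. At each step make a move at every point of the current set where one is possible. Simultaneous moves take place in disjoint balls. We obtain a sequence of Borel sets, all satisfying the bound on diameters.

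We claim that only finitely many moves are made at any given point $y$. Let $M$ bound the cardinalities of balls of radius $D+\lambda$. Choose $\rho$ so large that $\eta=(D+\lambda)/\rho$ satisfies
$$e^{-\eta}-M(e^\eta-e^{-\eta})\ge\tfrac12,$$
and put $\kappa(x)=e^{-d(x,y)/\rho}$. A move at $x$ changes $\kappa(U)$ by
$$\kappa(P)-\kappa(Q)\ge\kappa(x)\big(e^{-\eta}(|Q|+1)-e^\eta|Q|\big)\ge\kappa(x)/2.$$
Thus $\kappa(U)$ never decreases, and each move at $y$ increases it by at least $1/2$. Since $\kappa(U)\le e^{h_G(\rho)}<\infty$, the claim follows.

Hence the sequence stabilizes on every finite set. Let $U$ be its limit, which is Borel. Every finite subset of $U$ lies in a term of the sequence, so the $\lambda$-clusters of $U$ have diameter at most $2D$. If \eqref{e:opt} failed for $U$ and a ball centered at $x$, there would be infinitely many moves at $x$.
\end{proof}

\begin{thm}\label{t:dim}
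For every integer $\lambda\ge1$, the space $X$ is covered by $T=\lfloor6h_G(2\lambda)\rfloor+1$ Borel sets whose $\lambda$-clusters have diameter at most $2T\lambda$.
\end{thm}

\begin{proof}
Put $Y_0=X$. For $t=0,\dots,T-1$, let $U_t\subseteq Y_t$ be given by Lemma \ref{l:opt} with $D=T\lambda$, and put $Y_{t+1}=Y_t\setminus U_t$. We must show that $Y_T$ is empty.

Suppose that $y\in Y_T$, and let $v_t(s)=|Y_t\cap B(y,s\lambda)|$. Then $v_t(0)=1$ for $t\le T$. By \eqref{e:opt},
$$v_t(s+1)\ge v_t(s)+v_{t+1}(s)\qquad(0\le s,t<T).$$
Induction on $s$ gives $v_t(s)\ge2^s$ whenever $s+t\le T$. Together with \eqref{e:ball}, this yields
$$2^T\le|B(y,T\lambda)|\le e^{h_G(2\lambda)+T/2}.$$
Since $\log2-1/2>1/6$, we get $T\le6h_G(2\lambda)$, a contradiction.
\end{proof}

\section{Walls}\label{s:walls}

\begin{defin}
Let $r\ge1$ be an integer. An \emph{$r$-wall} in $G$ is a pair $(A,B)$ of Borel sets such that $d(A,B)>r$ and all $r$-clusters of $X\setminus B$ are finite. Its \emph{body} is $Z=X\setminus(A\cup B)$. A \emph{thinning} of a $2r$-wall $(A,B)$ is an $r$-wall $(A',B')$ with $A\subseteq A'$ and $B\subseteq B'$.
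\end{defin}

The body of a thinning lies in the original body. Deleting edges can only increase distances, so an $r$-wall in $G$ is an $r$-wall in every Borel subgraph of $G$ with vertex set $X$.

\subsection{The lightest thinning}

\begin{lemma}\label{l:light}
Let $(A,B)$ be a $2r$-wall with body $Z$, and let $W\colon X\to(0,\infty)$ be Borel. There is a thinning whose body $Z'$ satisfies
\begin{equation}\label{e:light}
W(Z'\cap S)\le\tfrac12W(Z\cap S)+W(Z\cap\partial_rS)
\end{equation}
for every finite set $S\subseteq X$.
\end{lemma}

\begin{proof}
Each $r$-cluster $Q$ of $Z$ is finite. Consider the pairs of subsets $A_Q,B_Q\subseteq Q$ with $d(A\cup A_Q,B\cup B_Q)>r$. The pair of empty sets is one of them. Choose the pair that minimizes $W(Q\setminus(A_Q\cup B_Q))$, breaking ties by the fixed order. Put
$$A'=A\cup\bigcup_QA_Q,\qquad B'=B\cup\bigcup_QB_Q.$$
These sets are Borel. Distinct clusters are more than $r$ apart, so $(A',B')$ is a thinning.

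For $j=1,2$ let
$$A_j=\{x:d(x,A)\le(j-1)r\},\qquad B_j=\{x:d(x,A)>jr\}.$$
Since $d(A,B)>2r$, both pairs $(A_j,B_j)$ are thinnings. Their bodies $L_1,L_2$ are disjoint subsets of $Z$. Given a finite set $S$, choose $j$ with $W(L_j\cap S)\le\frac12W(Z\cap S)$, and put
$$A''=A\cup(A_j\cap S)\cup(A'\setminus N_r(S)),$$
$$B''=B\cup(B_j\cap S)\cup(B'\setminus N_r(S)).$$

Let $x\in A''$ and $y\in B''$. Then either $(x,y)\in A_j\times B_j$, or $(x,y)\in A'\times B'$, or one of the two points lies in $S$ and the other outside $N_r(S)$. In every case $d(x,y)>r$. So $(A'',B'')$ is a thinning. Its body coincides with $L_j$ on $S$, with $Z$ on $\partial_rS$, and with $Z'$ outside $N_r(S)$.

Apply minimality in each of the finitely many clusters $Q$ that meet $N_r(S)$. Adding the inequalities and canceling the common part outside $N_r(S)$, we obtain
$$W(Z'\cap N_r(S))\le W(L_j\cap S)+W(Z\cap\partial_rS).$$
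This implies \eqref{e:light}.
\end{proof}

\begin{cor}\label{c:kernel}
Let $0<\theta\le1$. For $y\in X$ put $\kappa_y(x)=e^{-\theta d(x,y)/r}$. The thinning from Lemma \ref{l:light} satisfies
$$(W\kappa_y)(Z')\le\big(\tfrac12+2\theta\big)(W\kappa_y)(Z)\qquad\text{for every }y\in X.$$
\end{cor}

\begin{proof}
Let $q=e^{-\theta/r}$ and $b_s=(1-q)q^s$. Then
$$\sum_{s\ge0}b_s1_{B(y,s)}=\kappa_y,\qquad \sum_{s\ge0}b_s1_{B(y,s+r)}\le e^\theta\kappa_y.$$
Hence $\sum_sb_s1_{\partial_rB(y,s)}\le(e^\theta-1)\kappa_y\le2\theta\kappa_y$. Take $S=B(y,s)$ in \eqref{e:light}, multiply by $b_s$ and sum over $s$.
\end{proof}

\subsection{Thinning walls one after another}

\begin{lemma}\label{l:online}
Fix a subexponential Borel graph $G$, an integer $r\ge1$ and $0<\theta\le1$. To every sequence $w_1,w_2,\dots$ of $2r$-walls one can assign thinnings $w_1',w_2',\dots$, with $w_i'$ depending only on $w_1,\dots,w_i$, so that the following holds. Let $n_i(x)$ and $n_i'(x)$ be the numbers of indices $j\le i$ such that $x$ lies in the body of $w_j$ and of $w_j'$, respectively. Then
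$$n_i'(x)\le\tfrac12e^{5\theta}\,n_i(x)+\frac{2h_G(r/\theta)}{\theta}\qquad\text{for all $i$ and all $x\in X$.}$$
\end{lemma}

\begin{proof}
Put $p=\frac12+2\theta$, $h=h_G(r/\theta)$, and
$$W_i(x)=(1+\theta)^{n_i'(x)}(1+p\theta)^{-n_i(x)},\qquad W_0=1.$$
Each $W_i$ is positive, bounded and Borel. Define $w_i'$ recursively as the thinning of $w_i$ given by Lemma \ref{l:light} for the weight $W_{i-1}$.

Let $Z$ and $Z'$ be the bodies of $w_i$ and $w_i'$. The ratio $W_i/W_{i-1}$ equals $1$ outside $Z$. It equals $1/(1+p\theta)$ on $Z\setminus Z'$ and $(1+\theta)/(1+p\theta)$ on $Z'$. By Corollary \ref{c:kernel}, for every $y\in X$,
$$(W_i\kappa_y)(Z)=\frac{(W_{i-1}\kappa_y)(Z)+\theta\,(W_{i-1}\kappa_y)(Z')}{1+p\theta}\le(W_{i-1}\kappa_y)(Z).$$
So $(W_i\kappa_y)(X)$ does not increase with $i$. As $\kappa_y(y)=1$, it follows that
$$W_i(y)\le(W_i\kappa_y)(X)\le\kappa_y(X)\le e^h.$$
Take logarithms and use $\log(1+\theta)\ge\theta/(1+\theta)$ and $\log(1+p\theta)\le p\theta$. This gives
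$$n_i'(y)\le(1+\theta)p\,n_i(y)+\frac{(1+\theta)h}{\theta}.$$
Finally, $(1+\theta)p=\frac12(1+\theta)(1+4\theta)\le\frac12e^{5\theta}$ and $1+\theta\le2$.
\end{proof}

\section{Hyperfiniteness. Infinite Kolmogorov--Ostrand colorings}

\subsection{Walls at all scales}\label{s:all}

Let $\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ be subexponential Borel graphs on $X$, and let $\theta_k\in(0,1/6]$ for $k\ge0$. Put $h_k=h_{\Gamma_k}(2^k/\theta_k)$ and
\begin{equation}\label{e:M}
M_k=\sum_{l\ge k}2^{k-l}\,e^{5(\theta_k+\dots+\theta_{l-1})}\Big(1+\frac{3h_l}{\theta_l}\Big).
\end{equation}
For $l=k$ the sum in the exponent is empty. Note that
\begin{equation}\label{e:rec}
M_k=1+\frac{3h_k}{\theta_k}+\tfrac12e^{5\theta_k}M_{k+1}.
\end{equation}
In particular, if $M_0$ is finite, then all $M_k$ are finite.

\begin{lemma}\label{l:system}
There are disjoint finite index sets $I_0,I_1,\dots$ and, for $i\in I_m$ and $0\le k\le m$, $2^k$-walls $(A_i^k,B_i^k)$ in $\Gamma_k$ with bodies $Z_i^k$, such that:
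\begin{enumerate}
\item the sets $A_i^m$, $i\in I_m$, cover $X$;
\item for $i\in I_m$, the $2^m$-clusters of $X\setminus B_i^m$ in $\Gamma_m$ have bounded diameters;
\item $A_i^{k+1}\subseteq A_i^k$ and $B_i^{k+1}\subseteq B_i^k$ whenever $i\in I_m$ and $k<m$;
\item for each $k$, every point lies in $Z_i^k$ for at most $M_k$ indices $i\in\bigcup_{m\ge k}I_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{t:dim} to $\Gamma_m$ with $\lambda=3\cdot2^m$, and denote the resulting sets by $A_i^m$, $i\in I_m$. We take $I_0,I_1,\dots$ to be consecutive intervals of positive integers. Since $\theta_m\le1/6$,
\begin{equation}\label{e:I}
|I_m|\le1+6h_{\Gamma_m}(6\cdot2^m)\le1+h_m/\theta_m.
\end{equation}
Let $B_i^m$ be the complement of the $2^m$-neighborhood of $A_i^m$ in $\Gamma_m$. Each $2^m$-cluster of $X\setminus B_i^m$ lies in the $2^m$-neighborhood of a single $3\cdot2^m$-cluster of $A_i^m$. So $(A_i^m,B_i^m)$ is a $2^m$-wall, and (1) and (2) hold.

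The other walls are defined by induction on $i$ and, for a fixed $i\in I_m$, by downward induction on $k<m$. The pairs $(A_j^{k+1},B_j^{k+1})$ with $j\le i$ and $j\in\bigcup_{l>k}I_l$ are already defined. They are $2^{k+1}$-walls in $\Gamma_{k+1}$, hence also in $\Gamma_k$. Apply Lemma \ref{l:online} to this sequence, with the graph $\Gamma_k$, $r=2^k$ and $\theta=\theta_k$. Let $(A_i^k,B_i^k)$ be the thinning of the last term. The earlier terms receive the same thinnings as before, because in that lemma a thinning does not depend on later walls. This gives (3).

For a fixed $i$, let $\nu_k(x)$ be the number of $j\le i$ in $\bigcup_{l\ge k}I_l$ with $x\in Z_j^k$. By Lemma \ref{l:online} and \eqref{e:I},
$$\nu_k(x)\le|I_k|+\tfrac12e^{5\theta_k}\nu_{k+1}(x)+\frac{2h_k}{\theta_k}\le1+\frac{3h_k}{\theta_k}+\tfrac12e^{5\theta_k}\nu_{k+1}(x).$$
We have $\nu_k=0$ for all large $k$. Downward induction and \eqref{e:rec} give $\nu_k(x)\le M_k$ for every $k$. This bound does not depend on $i$, which proves (4).
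\end{proof}

\begin{thm}\label{t:crit}
If $M_0<\infty$, then $\Gamma=\bigcup_k\Gamma_k$ is hyperfinite.
\end{thm}

\begin{proof}
Use the walls of Lemma \ref{l:system}. For $i\in I_m$ we have
$$A_i^m\subseteq A_i^0\subseteq X\setminus B_i^m.$$
So every $x$ has a least index $i_m(x)\in I_m$ with $x\in A^0_{i_m(x)}$. Declare $x\mathrel{E_m}y$ if $i_m(x)=i_m(y)$ and, for this common index $i$, the points $x,y$ lie in the same $2^m$-cluster of $X\setminus B_i^m$ in $\Gamma_m$. Then $E_m$ is a Borel equivalence relation. Each of its classes is finite and lies in a component of $\Gamma$.

Let $xy$ be an edge of $\Gamma_k$, and let $i\in I_m$ with $m\ge k$. Suppose that neither $x$ nor $y$ lies in $Z_i^k$. No edge of $\Gamma_k$ joins $A_i^k$ to $B_i^k$, so the two points both lie in $A_i^k$ or both lie in $B_i^k$. Therefore both lie in $A_i^0$ or neither does. By Lemma \ref{l:system}(4), this conclusion fails for at most $2M_k$ of the indices $i$ under consideration. Hence $i_m(x)=i_m(y)$ for all large $m$. Since $x$ and $y$ are adjacent in $\Gamma_m$, we get $x\mathrel{E_m}y$ for all large $m$.

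The relations $F_n=\bigcap_{m\ge n}E_m$ are Borel, increase with $n$ and have finite classes. Their union is an equivalence relation that contains every edge of $\Gamma$. So it is the connectedness relation of $\Gamma$.
\end{proof}

\subsection{Growth below $e^{\sqrt r}$}

\begin{proof}[Proof of Theorem \ref{t:KO}]
We may assume that $a\ge1$. Put $\alpha=\gamma/(1-\gamma)<1$, and choose $\theta\in(0,1/6]$ with $e^{5\theta}2^{\alpha-1}<1$. Take $\Gamma_k=G$ and $\theta_k=\theta$ for all $k$. By Lemma \ref{l:h}(1), $1+3h_l/\theta\le C_12^{l\alpha}$. So
$$M_k\le C_12^{k\alpha}\sum_{j\ge0}\big(e^{5\theta}2^{\alpha-1}\big)^j=C_22^{k\alpha},$$
where the constants depend only on $a$ and $\gamma$.

Choose $k$ with $\lambda\le2^k<2\lambda$, and put
$$V_m=X\setminus\bigcup_{i\in I_m}Z_i^k\qquad(m\ge k).$$
By Lemma \ref{l:system}(4), each point misses at most $M_k\le2C_2\lambda^\alpha$ of these sets. A point of $V_m$ lies in $A_i^k$ for some $i\in I_m$. Since $V_m\subseteq A_i^k\cup B_i^k$ and $d(A_i^k,B_i^k)>\lambda$, its whole $\lambda$-cluster in $V_m$ lies in $A_i^k$. That cluster is therefore contained in a $2^m$-cluster of $X\setminus B_i^m$, and Lemma \ref{l:system}(2) bounds its diameter.
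\end{proof}

For Theorem \ref{t:main} we first remove the dependence of the constants on the center.

\begin{lemma}\label{l:unif}
Under the hypotheses of Theorem \ref{t:main}, there are Borel graphs $H_1\subseteq H_2\subseteq\cdots$ with union $\bigcup_jG_j$ such that
$$|B_{H_n}(x,r)|\le e^{2n\varphi(r)}\qquad\text{for all }n,x,r.$$
\end{lemma}

\begin{proof}
For $j\le n$, let $X_{j,n}$ be the Borel set of all $x$ such that $|B_{G_j}(x,r)|\le e^{n\varphi(r)}$ for every $r$. Let $H_n$ consist of the pairs that, for some $j\le n$, are edges of $G_j$ with both ends in $X_{j,n}$. These graphs increase and have the required union.

Consider a ball $S=B_{H_n}(x,r)$ with more than one point. Let $j\le n$ be the largest index such that $X_{j,n}$ meets $S$, and take $z\in X_{j,n}\cap S$. Every edge of $H_n$ with ends in $S$ belongs to $G_j$. Hence $S\subseteq B_{G_j}(z,2r)$, and $|S|\le e^{n\varphi(2r)}\le e^{2n\varphi(r)}$.
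\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
With $H_n$ as in Lemma \ref{l:unif}, put
$$n(k)=\lceil\log(k+2)\rceil,\qquad\Gamma_k=H_{n(k)},\qquad\theta_k=\tfrac16(k+1)^{-2c/3}.$$
The graphs $\Gamma_k$ are subexponential by Lemma \ref{l:h}(2), and their union is $\bigcup_jG_j$. Since $2c/3>1$, the series $\sum\theta_k$ converges.

We have $2^k/\theta_k\ge2^{k+1}$, so Lemma \ref{l:h}(2) gives
$$\frac{h_k}{2^k\theta_k}\le\frac{C\,n(k)^2}{\theta_k^2\,(k+1)^{2c}}=\frac{36\,C\,n(k)^2}{(k+1)^{2c/3}},$$
where $C$ depends only on $c$. The right side is summable. By \eqref{e:M},
$$M_0\le e^{5\sum_k\theta_k}\Big(2+3\sum_{k\ge0}\frac{h_k}{2^k\theta_k}\Big)<\infty.$$
Now apply Theorem \ref{t:crit}.
\end{proof}

\begin{cor}
Let a countable group act on $X$ by Borel automorphisms. Suppose that every orbit of every finitely generated subgroup has a Schreier graph of growth $\exp(O(r^\gamma))$, where $\gamma<1/2$ may depend on the subgroup and on the orbit. Then the orbit equivalence relation is hyperfinite.
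\end{cor}

\begin{proof}
Enumerate the group, and let $G_j$ be the Schreier graph of its first $j$ elements. Since $r^\gamma=O(\varphi(r))$ for every $\gamma<1/2$, Theorem \ref{t:main} applies.
\end{proof}

\begin{remark}
Formula \eqref{e:M} shows where this proof stops. An error made at scale $2^l$ is divided by about $2^l$ on the way down to scale $1$. For growth $e^{r^\gamma}$ our bound on that error has order $2^{l\gamma/(1-\gamma)}$, so the resulting series converges only for $\gamma<1/2$. We do not claim that $1/2$ is a threshold for hyperfiniteness.
\end{remark}

\begin{question}
For which $\gamma\in[1/2,1)$ does every Borel graph of uniform growth $\exp(O(r^\gamma))$ have an infinite Kolmogorov--Ostrand $1$-coloring of finite defect?
\end{question}

\begin{question}
Do the Schreier graphs of free Borel actions of the first Grigorchuk group, or of $\mathbb Z\wr\mathbb Z$, have such colorings?
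\end{question}

\end{document}
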